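\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\alph*),itemsep=1pt}

\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ent}{Ent}

\title{Thin ends, unions of wallings, and a non-treeable planar graphing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
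We prove that every locally countable Borel graph with no thick end generates a treeable equivalence relation.
This extends the theorem of Chen--Poulin--Tao--Tserunyan on locally finite graphs of bounded tree-width, and removes the accessibility hypothesis from a theorem of Jard\'on-S\'anchez.
A coarse version extends the corresponding theorem on quasi-trees.
Both follow from a procedure that merges countably many wallings into one proper walling.
In the other direction, we construct an $8$-regular measure-preserving Borel graph with planar components whose equivalence relation is not treeable on any conull set, answering a question of Jard\'on-S\'anchez.
Consequently, excluding a finite graph $H$ as a minor forces treeability if and only if $H$ is planar.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is how the large-scale shape of a Borel graph constrains the equivalence relation it generates.
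A Borel equivalence relation $E$ on a standard Borel space is a \defn{CBER} if its classes are countable.
A \defn{graphing} of $E$ is a Borel graph whose components are the $E$-classes, and $E$ is \defn{treeable} if it has an acyclic graphing.
Given a Borel probability measure $\mu$, we call $E$ \defn{$\mu$-treeable} if it is treeable on a conull Borel set.

Chen, Poulin, Tao and Tserunyan \cite[Theorems 1.1, 1.4]{CPTT} proved that a CBER is treeable if it has a locally finite graphing whose components are quasi-trees or have bounded tree-width.
We replace the uniform bounds in these hypotheses by a condition on each end separately, and we drop local finiteness from the second.
We then show that the natural next step, to an arbitrary excluded minor, is false.

\subsection{Notions of thin end}

An end of a graph is \defn{thick} if it contains infinitely many disjoint rays, and \defn{thin} otherwise.
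By Halin's grid theorem \cite{Hal}, a graph has a thick end iff it has the $\N\times\N$ grid as a minor.
Bounded tree-width, by comparison, amounts to excluding some \emph{finite} grid.
Jard\'on-S\'anchez \cite{Jar} proved treeability for locally finite Borel graphs with no thick end whose components are \defn{accessible}, meaning that any two ends are separated by a bounded number of edges.
He left open whether accessibility is needed.

\begin{theorem}[Corollary \ref{cor:thin}]\label{intro:thin}
If a CBER has a graphing with no thick end, not necessarily locally finite, then it is treeable.
\end{theorem}

For a graph meeting none of the earlier hypotheses, attach to the $k$th vertex of a ray a bi-infinite strip of the square grid of width $k$.

Call an end of a locally finite graph \defn{coarsely thin} if for some $n$, depending on the end, every finite set can be separated from it by $n$ balls of radius $n$.
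Thin ends are coarsely thin, and so are all ends of a quasi-tree \cite[\S5]{CPTT}.
The next result therefore contains both of the theorems of \cite{CPTT} quoted above.

\begin{theorem}[Corollary \ref{cor:coarse}]\label{intro:coarse}
If a CBER has a locally finite graphing all of whose ends are coarsely thin, then it is treeable.
\end{theorem}

\subsection{Countably many families of cuts}

The general criterion \cite[Theorem 1.5]{CPTT} asks for one family of cuts that approaches every end.
We allow the family to depend on the end.
A \defn{cut} in a connected locally finite graph is a vertex set with finite boundary such that it and its complement are connected.

\begin{theorem}[Corollary \ref{cor:cuts}]\label{intro:cuts}
Let $G$ be a locally finite graphing of $E$.
For each $n\in\N$, let $C\mapsto\cH_n(C)$ be a Borel assignment of a family of cuts to each component.
Suppose that in every component $C$:
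\begin{enumerate}[label=(\roman*)]
\item for each $n$, each vertex is on the boundary of only finitely many members of $\cH_n(C)$;
\item for each end, there is an $n$ such that $\cH_n(C)$ contains a neighborhood basis for that end.
\end{enumerate}
Then $E$ is treeable.
\end{theorem}

The union of the families need not satisfy (i).
Instead we use them in turn.
Around the ends missed so far, we collapse the parts of the graph already cut off, and trim the next family to respect the collapse.
This resembles the passage to torsos of a tree decomposition in \cite{Jar}, but requires no nestedness.
The recursion is well-founded, and its output is a proper walling in the sense of \cite{CPTT}.
We carry it out for abstract Boolean algebras (Theorem \ref{thm:merge}), so that it also applies in the presence of infinite degrees.
A different extension of the method of \cite{CPTT}, to increasing unions of median graphs, appears in \cite{CTT}.

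\subsection{Planar graphs and excluded minors}

Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT} proved $\mu$-treeability for locally finite planar graphs with a Borel $2$-basis.
Jard\'on-S\'anchez \cite{Jar} proved it for all locally finite Borel graphs with accessible planar components, and asked whether planarity alone suffices.
Ishikura \cite{Ish} recently proved the weaker conclusion of soficity in the measure-preserving case, and records the question as open.
The answer is negative.

\begin{theorem}[Theorem \ref{thm:planar}]\label{intro:planar}
There is a CBER with an ergodic invariant probability measure $\mu$ and an $8$-regular graphing with planar components which is not $\mu$-treeable.
\end{theorem}

Every finite planar graph is a minor of the $\N\times\N$ grid, and every minor of a planar graph is planar.
So Theorems \ref{intro:thin} and \ref{intro:planar} give the exact range of the excluded minor criterion.

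\begin{corollary}
For a finite graph $H$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $H$ is planar.
\item Every CBER with an $H$-minor-free graphing is treeable.
\item Every CBER with an invariant probability measure $\mu$ and a bounded degree $H$-minor-free graphing is $\mu$-treeable.
\end{enumerate}
\end{corollary}

The example comes from an infinite tower of planar surfaces.
Each is obtained by gluing components of the next one along circles and then twisting.
This was suggested by Maskit's description of planar covers \cite{Mas} and by Dunwoody's inaccessible group \cite{Dun}.
The twists force a small $\Z/2$-cocycle that can be deformed to zero through small cocycles to shrink exponentially along the tower.
A treeing would write every cocycle as a sum of boundedly many of these, which turns out to be impossible.

\begin{remark}
The proof uses expansion properties of the measure, which may be lost in an extension.
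It therefore does not decide the version of the question in which additional randomness is allowed, posed by Sol\'e-Pi \cite{Sol} for minor-excluded unimodular random graphs.
Nor do we decide whether one-ended planar graphs are treeable without discarding a null set.
\end{remark}

\section{Preliminaries}

\subsection{Graphs and ends}

For a vertex set $A$, let $\neg A$ be its complement, $N(A)$ the set of its neighbors in $\neg A$, and $\partial A:=N(A)\cup N(\neg A)$ its boundary.
An \defn{end} $\omega$ is a class of rays, two rays being equivalent if no finite set separates their tails.
For finite $Z$, let $C(Z,\omega)$ be the component of $G-Z$ containing tails of the rays in $\omega$.
Let $\Dom(\omega)$ be the set of vertices that lie in $Z\cup C(Z,\omega)$ for every finite $Z$.

\begin{theorem}[Halin \cite{Hal}, Gollin--Heuer {\cite[\S5.1]{GH}}]\label{thm:defining}
Let $\omega$ be an end of a graph with no thick end.
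Then $\Dom(\omega)$ is finite, and there are vertex sets $T_0,T_1,\dotsc$ of bounded finite size such that $T_i\cap T_j\subseteq\Dom(\omega)$ for $i\ne j$ and the sets $C(T_i,\omega)$ decrease to $\emptyset$.
\end{theorem}

Indeed, the number of disjoint rays in a thin end is bounded \cite{Hal}.
If $\Dom(\omega)$ were infinite, we could greedily build a subdivided infinite clique, and hence a thick end.
So $\omega$ has finite \emph{combined degree}, which is the hypothesis under which \cite{GH} provides the $T_i$.

\subsection{CBERs and wallings}

For a CBER $(X,E)$, fix Borel maps $\gamma_i$ with $[x]_E=\{\gamma_ix\mid i\in\N\}$.
An assignment $C\mapsto\cH(C)\subseteq 2^C$ to the $E$-classes is \defn{Borel} if the set of pairs $(x,\{i\mid\gamma_ix\in H\})$ with $H\in\cH([x]_E)$ is Borel in $X\times2^\N$.
Two subsets $A,B$ of a set \defn{cross} if $A\cap B$, $A\cap\neg B$, $\neg A\cap B$ and $\neg A\cap\neg B$ are all nonempty.

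\begin{theorem}[{\cite[Theorem 1.7]{CPTT}}]\label{thm:CPTT}
A CBER is treeable if it has a Borel assignment of a \defn{proper walling} to each class $C$.
This is a family $\cH\subseteq2^C$, containing $\emptyset$ and closed under complements, such that:
\begin{enumerate}[label=(\roman*)]
\item $\cH$ is \defn{finitely separating}: any two points are separated by only finitely many members;
\item each set of points no two of which are separated by a member is finite;
\item each member crosses only finitely many others;
\item for each $H\in\cH\setminus\{\emptyset,C\}$, only finitely many members are minimal among those properly containing $H$.
\end{enumerate}
\end{theorem}

\section{Merging countably many wallings}

Let $X$ be a countable set, and $\cB\subseteq2^X$ a countable Boolean algebra containing the finite sets.
An \defn{end of $\cB$} is a nonprincipal ultrafilter on $\cB$.
The ends form a compact space.

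\begin{definition}
A family $\cH\subseteq\cB$ is \defn{tame} if it is closed under complements and each $B\in\cB$ crosses only finitely many of its members.
It \defn{resolves} an end $\omega$ if each $B\in\omega$ contains a member of $\cH\cap\omega$.
\end{definition}

A tame family is finitely separating: if $x\in H\not\ni y$, then $H$ crosses $\{x,y\}$ unless $H=\{x\}$ or $\neg H=\{y\}$.

\begin{lemma}\label{lem:resolve}
Let $\cH$ be tame, $\omega$ an end, and $x\in X$.
Then $\cH$ fails to resolve $\omega$ iff $x$ lies in only finitely many members of $\cH\setminus\omega$.
\end{lemma}
\begin{proof}
Suppose $B\in\omega$ contains no member of $\cH\cap\omega$.
We may assume $x\notin B$; fix $y\in B$.
If $x\in K\in\cH\setminus\omega$, then $\neg K$ meets both $B$ and $\neg B$.
So $K$ either crosses $B$, or misses $B$ and thus separates $x,y$.
There are finitely many such $K$.

If $\cH$ resolves $\omega$, then each pair $\{x,y\}$ lies in a member of $\cH\setminus\omega$.
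So the members containing $x$ cover $X$, which finitely many sets outside $\omega$ cannot do.
\end{proof}

\begin{definition}
A partition $\cP\subseteq\cB$ of $X$ is \defn{admissible} if for each $B\in\cB$, only finitely many pieces meet both $B$ and $\neg B$.
Then the union $B^\cP$ of the pieces contained in $B$ belongs to $\cB$.
Let $\Omega(\cP)$ be the compact set of ends containing no piece.
Let $\cH^\cP$ consist of the pieces, the sets $H^\cP$ for $H\in\cH$, and the complements of all these.
\end{definition}

\begin{lemma}\label{lem:trim}
If $\cH$ is tame and $\cP$ is admissible, then $\cH^\cP$ is tame, and it resolves every end in $\Omega(\cP)$ that $\cH$ resolves.
\end{lemma}
\begin{proof}
Call a set \emph{good} if it crosses only finitely many members of $\cH^\cP$.
Subsets of a piece are good.
So is any union of pieces $A\in\cB$, because $A$ crosses no piece, and crosses $H^\cP$ only if it crosses $H$.
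Taking $A$ to be a union of two pieces shows, as above, that $\cH^\cP$ is finitely separating.

If $K$ crosses $A\cup A'$ but neither $A$ nor $A'$, then $A,A'$ are nonempty and lie on opposite sides of $K$.
Hence the union of two good sets is good.
Each $B\in\cB$ is the union of $B^\cP$ and finitely many subsets of pieces, so $\cH^\cP$ is tame.
Finally, if $H\in\omega\in\Omega(\cP)$, then $H\supseteq H^\cP\in\omega$.
\end{proof}

\begin{definition}
A \defn{core} of a tame family $\cH$ is a subfamily that covers $X$ and has the form $u=\cH\setminus\omega$, where $\omega$ is an end not resolved by $\cH$.
By Lemma \ref{lem:resolve}, each member of $u$ is contained in a maximal one.
Let $\cP_u$ be the partition of $X$ in which two points share a piece iff they lie in the same maximal members of $u$.
\end{definition}

\begin{lemma}\label{lem:core}
Let $\cH$ be tame.
\begin{enumerate}
\item For each core $u$, the partition $\cP_u$ is admissible.
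\item $\Omega(\cP_u)$ consists of the ends $\omega$ with $\cH\setminus\omega=u$, and $\cH$ resolves none of them.
\item Given $B\in\cB$, for all but finitely many cores $u$, one of $B,\neg B$ lies within a piece of $\cP_u$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $u=\cH\setminus\omega$.
Two distinct maximal members of $u$ that meet must cross, since their union is not in $\omega$.
So each maximal member meets finitely many others.
It is therefore a finite union of pieces, each of which is in $\cB$.
Now let $B\in\cB$; by symmetry, assume $B\notin\omega$.
A member of $u$ meeting both $B$ and $\neg B$ either crosses $B$ or contains it.
There are finitely many such members, by tameness and Lemma \ref{lem:resolve}.

(b) By the proof of (a), an end $\omega$ contains no piece iff $u\subseteq\cH\setminus\omega$.
This inclusion forces equality, since both sides contain exactly one set from each complementary pair in $\cH$.
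The last claim follows from Lemma \ref{lem:resolve}.

(c) A given $K$ is maximal in only finitely many cores.
Indeed, such a core contains each $H\in\cH$ with $H\subseteq K$ and omits each $H\supsetneq K$, so it is determined by its members crossing $K$.

We may assume there are $x\in B$ and $y\notin B$.
After discarding finitely many cores, no maximal member of $u=\cH\setminus\omega$ crosses $B$ or separates $x,y$.
By symmetry, assume $B\notin\omega$.
Then each maximal member containing $x,y$ contains $B$, and there is at least one.
Any other maximal member is contained in $B$ or in $\neg B$, and the former contradicts maximality.
So $B$ lies in one piece.
\end{proof}

\begin{theorem}\label{thm:merge}
Let $\cH_0,\cH_1,\dotsc\subseteq\cB$ be tame families such that each end is resolved by one of them.
Then we may canonically construct a tame family $\cH$ that resolves every end and is a proper walling.
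\end{theorem}
\begin{proof}
We build a rooted tree whose nodes carry admissible partitions.
The root, at depth $0$, carries the partition into singletons.
To a node at depth $n$ carrying $\cP$, attach the tame family $\cK:=\cH_n^\cP$.
Give this node one child for each core $u\supseteq\cP$ of $\cK$, carrying $\cP_u$.
Then $\cP_u$ coarsens $\cP$.
By Lemmas \ref{lem:trim} and \ref{lem:core}(b), $\Omega(\cP_u)$ is a nonempty compact subset of $\Omega(\cP)$ containing no end resolved by $\cH_n$.
An infinite branch would thus give an end resolved by no $\cH_n$.
So there is no infinite branch.

Let $\cH$ be the union of the families attached to the nodes, together with $\emptyset$ and $X$.
It contains all singletons.
If $\omega\in\Omega(\cP)$ is not resolved by the family $\cK$ at that node, then $u=\cK\setminus\omega$ gives a child with $\omega\in\Omega(\cP_u)$.
This descent must stop, so $\cH$ resolves every end.

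Fix $B\in\cB$.
The nodes at which neither $B$ nor $\neg B$ lies within a piece are closed under taking parents.
The subtree they form is finitely branching by Lemma \ref{lem:core}(c), hence finite by K\H{o}nig's lemma.
At any other node, $B$ crosses no union of pieces.
So $\cH$ is tame.

This gives (i)--(iii) of Theorem \ref{thm:CPTT}.
For (iv), take complements: we must show that each $A\in\cH\setminus\{X\}$ has finitely many maximal proper subsets in $\cH$.
We may assume $|A|\ge2$.
Every ultrafilter containing $A$, principal or not, contains a member of $\cH$ properly contained in $A$.
By compactness, $A$ is a union of finitely many such members $A_1,\dots,A_m$.
Let $K$ be a maximal proper subset that neither equals nor crosses any $A_i$.
Then $K\not\subseteq A_i$ and $K\cup A_i\ne X$, so $K$ contains or misses each $A_i$.
Thus $K$ is a union of some of the $A_i$, and there are finitely many possibilities.
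\end{proof}

\begin{corollary}\label{cor:merge}
Suppose a CBER has Borel assignments $C\mapsto\cB(C)$ and $C\mapsto\cH_n(C)$ satisfying the hypotheses of Theorem \ref{thm:merge} on each class.
Then it is treeable.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:CPTT}, it suffices to see that $C\mapsto\cH(C)$ is Borel.
By Lusin--Novikov, $C$ and $\cB(C)$ can be enumerated in a Borel way from any $x\in C$.
The construction makes no choices, and it refers to ends only in the definition of a core.
By Lemma \ref{lem:resolve}, the cores $u\supseteq\cP$ of $\cK$ are exactly the families that
\begin{itemize}
\item are obtained from $\{K\in\cK\mid x\notin K\}$ by complementing finitely many members,
\item contain $\cP$, and
\item have no finite subfamily covering $C$.
\end{itemize}
So all quantifiers range over countable sets enumerated in a Borel way from $x$.
\end{proof}

\section{Graphs with thin ends}

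\subsection{Locally finite graphs}

For a connected locally finite graph, let $\cB$ be the algebra of vertex sets with finite boundary.
Its ends are the ends of the graph.
The two short arguments here follow \cite[\S5]{CPTT}.

\begin{corollary}\label{cor:cuts}
Under the hypotheses of Theorem \ref{intro:cuts}, $E$ is treeable.
\end{corollary}
\begin{proof}
Close each $\cH_n$ under complements.
Given $B\in\cB$, take a finite connected $Z\supseteq\partial B$.
If a cut $H$ crosses $B$, then the connected sets $H$ and $\neg H$ both meet $\partial B$, so $\partial H$ meets $Z$.
Thus each $\cH_n$ is tame, and Corollary \ref{cor:merge} applies.
\end{proof}

\begin{corollary}\label{cor:coarse}
A CBER with a locally finite graphing all of whose ends are coarsely thin is treeable.
\end{corollary}
\begin{proof}
Let $\cH_n$ consist of the cuts whose boundary is covered by $n$ balls of radius $n$.
Suppose infinitely many distinct $H_i\in\cH_n$ separate the endpoints of one edge.
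Pass to a subsequence along which $H_i$ converges pointwise to a set $H$, and each of the $n$ centers is constant or tends to infinity.
Then $\partial H$ is finite and nonempty, and eventually $H_i$ agrees with $H$ on $\partial H$.
Since $H_i$ and $\neg H_i$ are connected, this forces $H_i=H$, a contradiction.
So (i) of Theorem \ref{intro:cuts} holds.

Let $n$ witness that $\omega$ is coarsely thin, and let $Z$ be finite and connected.
There is a union $T$ of $n$ balls of radius $n$ with $C(T,\omega)\cap Z=\emptyset$.
Let $D$ be the component of $\neg C(T,\omega)$ containing $Z$.
Then $\neg D$ is a cut with $\partial D\subseteq\partial C(T,\omega)$, so $\neg D\in\cH_{n+1}$.
Moreover $C(T,\omega)\subseteq\neg D\subseteq C(Z,\omega)$.
This gives (ii).
\end{proof}

\subsection{Vertices of infinite degree}

Let $(X,G)$ be any countable connected graph.
For finite $R\subseteq X$, a component $D$ of $G-R$ is a \defn{full component of $R$} if $N(D)=R$.
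A \defn{separator} is a finite set with at least two full components.

We assume that each nonempty finite $R$ comes with an enumeration of $X$.
In a CBER these can be chosen in a Borel way.
Let $b(R,D)$ be the first element of $D$ in this enumeration.
This also lists the full components of $R$ as $D_0,D_1,\dotsc$.
If there are infinitely many, the sets $\bigcup_{i\ge m}D_i$ are the \defn{tails} of $R$.

\begin{definition}
Let $\cB$ consist of the sets $B\subseteq X$ that have a finite \defn{witness} $Z$, meaning that:
\begin{itemize}
\item $B\setminus Z$ is a union of components of $G-Z$;
\item for each $R\subseteq Z$, the set $B$ contains finitely or cofinitely many of the components of $G-Z$ with neighborhood $R$.
\end{itemize}
\end{definition}

Any finite $Z'\supseteq Z$ is again a witness.
Indeed, consider the components of $G-Z'$ with neighborhood $R$.
If $R\subseteq Z$, they are components of $G-Z$; otherwise they all lie in one component of $G-Z$.
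Thus $\cB$ is a countable Boolean algebra containing the finite sets.

To turn a separator into walls, we must decide where to put the vertices outside its full components.

\begin{definition}
Let $S$ be a separator.
Put $a(x):=\{x\}$ for $x\in S$, and $a(x):=N(Q)$ for $x$ in a component $Q$ of $G-S$.
For nonempty $A\subseteq S$, define a full component $p_S(A)$ of $S$ by downward recursion.
Let $p_S(S)$ be the first one.
For $A\subsetneq S$, the set $S\setminus A$ lies in a single component $D_A$ of $G-A$.
With $b:=b(A,D_A)$, put
\[
p_S(A):=\begin{cases}
\text{the full component of $S$ containing $b$}&\text{if there is one,}\\
p_S(A\cup a(b))&\text{otherwise.}
\end{cases}
\]
Here $a(b)\not\subseteq A$, because $b\in D_A$ and $D_A$ meets $S$.

Let $\pi_S(x)$ be the full component containing $x$ if there is one, and $p_S(a(x))$ otherwise.
The \defn{walls at $S$} are the sets $W_S(U):=\{x\mid\pi_S(x)\subseteq U\}$, where $U$ is a full component or a tail of $S$, together with their complements.
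They belong to $\cB$, with witness $S$.
Let $\cH_n$ be the family of walls at separators of size at most $n$.
\end{definition}

Since $p_S$ takes finitely many values, $W_S(U)=U$ for all sufficiently late tails $U$.

\begin{lemma}\label{lem:constant}
Let $R\subseteq X$ be finite, possibly empty.
\begin{enumerate}
\item Let $D$ be a full component of $R$.
Every finite set is contained in a finite $Z\supseteq R$ such that $Y:=Z\cap D$ is nonempty and connected, $R\subseteq N(Y)$, and the following holds.
If $S$ is a separator with $R\subsetneq S\subseteq R\cup(D\setminus Z)$, and $Q$ is the component of $G-S$ containing $Y$, then $D\setminus Q$ is connected and $\pi_S$ is constant on its complement.
\item For all but finitely many full components $D$ of $R$, and every separator $S$ with $R\subsetneq S\subseteq R\cup D$, the map $\pi_S$ is constant on $\neg D$.
\end{enumerate}
\end{lemma}
\begin{proof}
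In both parts, each $x\notin D$ has $a(x)\subseteq R$, and so lies in no full component of $S$.

(a) For nonempty $A\subseteq R$, the component $D_A$ is the one containing $D$, so it does not depend on $S$.
Choose $Z$ to contain all the vertices $b(A,D_A)$ and to meet the conditions on $Y$.
Let $C$ be the value of $\pi_S$ on $Q$.
We show by downward induction that $p_S(A)=C$ for all such $A$.
If $b=b(A,D_A)\notin D$, then $A\subsetneq A\cup a(b)\subseteq R$ and the induction hypothesis applies.
Otherwise $b\in Q$.
If $Q$ is full, then $p_S(A)=Q=C$.
If not, then $p_S(A)=p_S(N(Q))=C$, as $A\subseteq R\subseteq N(Q)$.
Thus $\pi_S$ is constant on $Q\cup\neg D$.

The set $D\setminus Q$ is connected because a full component other than $Q$ connects $S\setminus R$, and each component of $G-S$ inside $D$ has a neighbor in $S\setminus R$.

(b) For nonempty $A\subsetneq R$, the component $D_A$ is the one containing $R\setminus A$, so it depends on neither $D$ nor $S$.
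If $D$ contains none of the vertices $b(A,D_A)$, the same induction gives $p_S(A)=p_S(R)$ for all such $A$.
\end{proof}

\begin{lemma}\label{lem:tame}
Each $\cH_n$ is tame.
\end{lemma}
\begin{proof}
Let $B\in\cB$ have witness $Z_0$.
If a separator $S$ has infinitely many full components, then a late tail of $S$ lies in $B$ or in $\neg B$, and contains all but finitely many of the sets $W_S(U)$.
So each separator contributes finitely many walls crossing $B$.

Suppose infinitely many separators $S_i$ of size at most $n$ contribute one.
By the sunflower lemma, we may assume that $S_i\cap S_j=R\subsetneq S_i$ for all $i\ne j$.
Each $S_i\setminus R$ lies in a full component of $R$, and we may assume these components are all equal or all distinct.
Apply part (a) or (b) of Lemma \ref{lem:constant} accordingly.
For large $i$, the map $\pi_{S_i}$ is constant outside a connected set $M$ disjoint from $Z_0$.
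So each wall at $S_i$ has a side contained in $M$.
As $M$ lies in $B$ or in $\neg B$, no such wall crosses $B$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:resolved}
If $G$ has no thick end, then each end of $\cB$ is resolved by some $\cH_n$.
\end{proposition}
\begin{proof}
Let $\xi$ be an end of $\cB$.
Suppose first that for some finite $Z$, no component of $G-Z$ is in $\xi$.
For some $R\subseteq Z$, the union of the components with neighborhood $R$ is in $\xi$.
So $R$ has infinitely many full components, and all its tails are in $\xi$.
Every $B\in\cB$ contains or misses some tail of $R$.
Since late tails are walls, $\cH_{|R|}$ resolves $\xi$.

Otherwise $\xi$ contains a component of $G-Z$ for each finite $Z$, and these form a basis for $\xi$.
Along an exhaustion of $X$ by finite sets they decrease to $\emptyset$, so some ray has a tail in each of them.
They are thus the sets $C(Z,\omega)$ for an end $\omega$ of $G$.
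Take the sets $T_i$ of Theorem \ref{thm:defining}, of size at most $n$.
Put $R:=\Dom(\omega)$ and $D:=C(R,\omega)$.
Then $D$ is a full component of $R$, since each $v\in R$ lies in $C(R\setminus\{v\},\omega)$.

Let $Z$ and $Y$ be as in Lemma \ref{lem:constant}(a).
Choose $i$ such that $Y$ misses $T_i\cup C(T_i,\omega)$, and let $S\subseteq T_i$ be minimal such that $Y$ misses $C:=C(S,\omega)$.
By minimality, both $C$ and the component $Q\supseteq Y$ are full, so $S$ is a separator.
Each vertex of $R$ lies in $S\cup C$ and has a neighbor in $Y$, so $R\subseteq S$.
The inclusion is strict because $Y\subseteq D$.
Also $S\setminus R\subseteq D\setminus Z$, since $S=N(C)$, $C\subseteq D$ and $S\cap Y=\emptyset$.

By the lemma, $\pi_S$ takes the value $Q$ outside the connected set $D\setminus Q$, which misses $Z$.
Hence
\[
C\subseteq W_S(C)\subseteq D\setminus Q\subseteq C(Z,\omega).
\]
As $Z$ can be arbitrarily large, $\cH_n$ resolves $\xi$.
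\end{proof}

\begin{corollary}\label{cor:thin}
A CBER with a graphing that has no thick end is treeable.
\end{corollary}
\begin{proof}
The members of $\cB$ and $\cH_n$ are determined in a Borel way by finite data.
Apply Lemma \ref{lem:tame}, Proposition \ref{prop:resolved} and Corollary \ref{cor:merge}.
\end{proof}

\section{A non-treeable planar graphing}

This section is independent of the preceding two.

\subsection{Twisting a map}

\begin{definition}
A \defn{map} $\Delta$ is a multigraph cellularly embedded in an oriented surface, possibly disconnected or noncompact, such that every vertex has degree $8$ and every face is a $4$-gon.
We write $V$ and $F$ for its sets of vertices and faces.
A map is encoded by two permutations of its \defn{darts} (directed edges): the reversal $\iota$ and the rotation $\rho$ about the initial vertex.

A map is \defn{planar} if each component of the surface has genus $0$; its components are then planar graphs.
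It is \defn{polyhedral} if the graph is simple, each face has four distinct vertices, and two distinct faces share either at most one vertex or exactly the endpoints of a common edge.
\end{definition}

\begin{definition}
A \defn{pairing} $t$ on $\Delta$ is a perfect matching $v\leftrightarrow tv$ of $V$, together with a matching of the darts at $v$ with those at $tv$ that reverses their cyclic order.
It also matches the corners at $v$ with those at $tv$.
The pairing is \defn{free} if the multigraph whose vertices are the components of $\Delta$, with one edge for each pair, is a forest.
\end{definition}

Fix an integer $L\ge2$, to be chosen later.
Given $(\Delta,t)$, remove a small disc around each vertex and glue the boundary circles according to $t$.
This gives an oriented surface $\Sigma$, in which the edges of $\Delta$ join up into disjoint curves, called \defn{lines}.

Let $P$ be the $4$-regular multigraph on $F$ with one edge for each matched pair of corners, drawn in $\Sigma$ through those corners.
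The complement of $P$ in $\Sigma$ consists of one strip or annulus around each line.
Suppose a line runs through the edges $(e_i)$, with face $f_i$ to the left of $e_i$ and face $g_i$ to the right.
Its strip is then bounded by the $P$-walks $(f_i)$ and $(g_i)$.

\begin{definition}
The \defn{twisted map} $\Delta^t$ on $\Sigma$ is obtained from $P$ by drawing, across each strip, a \defn{rung} from $f_i$ to $g_{i+L}$ for every $i$.
\end{definition}

The rungs do not depend on the direction of the line.
The vertex set of $\Delta^t$ is $F$, each vertex meets four $P$-edges and four rungs, and the faces are the $4$-gons $f_if_{i+1}g_{i+L+1}g_{i+L}$.
So $\Delta^t$ is again a map.
Its darts form two copies of the darts of $\Delta$, and its permutations are given by fixed words in $\iota,\rho,t$.
For example, reversal is $t\rho$ on $P$-edges and $\iota(t\iota)^L$ on rungs.

\begin{lemma}\label{lem:structure}
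If $\Delta$ is planar and polyhedral and $t$ is free, then $\Delta^t$ is planar and polyhedral.
\end{lemma}
\begin{proof}
Each component of $\Sigma$ is a tree of genus $0$ surfaces glued along circles, so it has genus $0$.

Let $\mathcal F$ be the forest of components of $\Delta$.
The projection $P\to\mathcal F$ is locally injective, so each component of $P$ is a tree that embeds in $\mathcal F$.
Likewise each line projects onto a bi-infinite geodesic.
The two sides of its strip lie in distinct trees $\tau,\tau'$, since $f_0\ne g_0$ have the same projection.

The images of $\tau$ and $\tau'$ intersect in a subtree of $\mathcal F$ containing this geodesic.
That subtree has degrees at most $2$, because distinct faces share at most two vertices.
So it equals the geodesic.
Over any of its vertices, the line runs along the unique edge common to the faces belonging to $\tau$ and $\tau'$.
Hence at most one strip joins two given trees.

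It follows that $\Delta^t$ is simple and that its faces have four distinct vertices.
Two faces in the same strip meet in a rung or not at all.
Two faces in different strips have their common vertices in a single tree, which each of them meets in just one $P$-edge.
\end{proof}

\subsection{Random pairings}

A \defn{cluster} of $A\subseteq V$ is a component of the graph on $A$ that joins vertices at $\Delta$-distance at most $2$.
For $B\subseteq F$, let $\partial_PB$ be the set of $P$-edges between $B$ and $\neg B$.

The next lemma is a first moment computation of the usual kind for random regular graphs \cite{Bol}.
Compare (b) with the results on sparse factors of iid in \cite{Fra}, and (c) with the entropy inequalities of \cite{BS}.

\begin{lemma}\label{lem:random}
There are positive functions $c(\eta)$ and $\delta(\alpha)$ with the following property.
Consider finite maps with an even number $n\to\infty$ of vertices, in which all but $o(n)$ faces have four distinct vertices.
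For any fixed $\ell$ and $\eta,\alpha\in(0,\frac12)$, a uniformly random pairing satisfies the following with probability tending to $1$.
\begin{enumerate}
\item In the multigraph $\Delta\cup t$, at most $\sqrt n$ vertices lie on a cycle of length at most $\ell$ that uses a pair of $t$.
\item Each $t$-invariant $A\subseteq V$ with $|A|\le c(\eta)n$ has at least $(\frac12-\eta)|A|$ clusters.
\item Each $B\subseteq F$ with $|B|,|\neg B|\ge\alpha n$ has $|\partial_PB|\ge\delta(\alpha)n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A potential cycle with $k\ge1$ pairs is specified by $k$ short paths in $\Delta$.
There are $O_\ell(n^k)$ choices, each realized with probability $O_\ell(n^{-k})$.
Apply Markov's inequality.

(b) Degrees are bounded, so at most $\binom nkC^a$ sets have size $a$ and $k$ clusters, for an absolute constant $C$.
Also $\binom nk\le e^a(n/a)^k$.
A set of size $a$ is $t$-invariant with probability at most $(a/n)^{a/2}$.
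So the expected number of violations is at most
\[
\sum_{1\le a\le c(\eta)n}\bigl(C'(a/n)^\eta\bigr)^a
\]
with $C'$ absolute.
This tends to $0$ if $C'c(\eta)^\eta\le\frac12$.

(c) Given $B$, the \emph{pattern} of a dart is the word in $\{0,1\}^8$ recording which corners at its initial vertex, read in order from that dart, belong to faces in $B$.
Let $\nu$ be the law of the pattern of a uniformly random dart.
There are polynomially many possible $\nu$.
Each letter is $1$ with probability $|B|/2n$, so the entropy $\Ent(\nu)$ is at least some $h_\alpha>0$.

Take $B$ uniformly among the sets with a given $\nu$.
All but $o(n)$ faces are seen from four distinct vertices.
Shearer's inequality \cite{CGFS} and concavity of entropy therefore give
\[
4\Ent(B)-o(n)\le\sum_{v\in V}\Ent(\text{the restriction of $B$ to the faces at $v$})\le n\Ent(\nu).
\]
So there are at most $\exp(n\Ent(\nu)/4+o(n))$ such sets.

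Now fix one of them.
Generate $t$ by ordering $V$ at random, choosing a random dart at each vertex, and matching the $(2i-1)$st chosen dart to the $(2i)$th.
The patterns $(w_1,\dots,w_n)$ of these darts are uniformly distributed over the sequences in which each rotation class of words occurs as often as it does among the vertices.
By Stirling's formula there are $\exp(n\Ent(\nu)-o(n))$ such sequences, and each satisfies $\prod_i\nu(w_i)=\exp(-n\Ent(\nu))$.
So either the odd-indexed or the even-indexed half has $\nu$-product at least $\exp(-n\Ent(\nu)/2)$.
There are at most $\exp(n\Ent(\nu)/2)$ possibilities for that half.

If $|\partial_PB|<\delta n$, then $w_{2i}$ is the reverse of $w_{2i-1}$ for all but $\delta n$ indices $i$.
This leaves at most $\exp(\varepsilon n)$ possibilities for the other half, where $\varepsilon\to0$ as $\delta\to0$.
The expected number of violations with law $\nu$ is thus at most $\exp(-n\Ent(\nu)/4+\varepsilon n+o(n))$.
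Choose $\delta$ so that $\varepsilon<h_\alpha/4$.
\end{proof}

\subsection{A tower of measured maps}

A \defn{measured map} is a map whose darts form a standard Borel space with a finite measure, on which $\iota$ and $\rho$ are Borel and measure-preserving.
Pairings on it are required to be Borel and measure-preserving too.
The vertices, edges and faces inherit a measure $\mu$ for which double counting is valid.
We normalize so that $\mu(V)=1$; then $\mu(F)=2$.
Invariant null sets will be discarded without comment.
For Borel $A\subseteq V$, put
\[
\kappa(A):=\int_A\frac{d\mu(v)}{|\text{cluster of $v$ in $A$}|}.
\]

\begin{proposition}\label{prop:tower}
There is $h>0$, independent of $L$, for which the following holds.
There are planar polyhedral measured maps $\Delta_0,\Delta_1,\dotsc$ and pairings $t_j$ on $\Delta_j$, for $j\ge1$, such that $\Delta_{j-1}=\Delta_j^{t_j}$ and each $(\Delta,t)=(\Delta_j,t_j)$ satisfies:
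\begin{enumerate}
\item[(F)] $t$ is free;
\item[(S)] $\kappa(A)\ge(\frac12-\eta)\mu(A)$ for all rational $\eta\in(0,\frac12)$ and all $t$-invariant Borel $A\subseteq V$ with $\mu(A)<c(\eta)$;
\item[(X)] $\mu(\partial_PB)\ge h\min(\mu(B),\mu(\neg B))$ for all Borel $B\subseteq F$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Limits.}
Consider a tower of finite maps $\Delta_0,\dots,\Delta_k$ with $\Delta_{j-1}=\Delta_j^{t_j}$.
A dart of $\Delta_0$ is a dart of $\Delta_j$ together with $j$ bits.
So the tower is encoded by these bits and by an action of a fixed countable free group $\Gamma$ on the darts of $\Delta_0$.
The generators act as $\iota_j,\rho_j,t_j$ and the bit flips, and trivially for $j>k$.
For each $\gamma\in\Gamma$, color the darts with four colors so that color $0$ marks the fixed points of $\gamma$, and $x,\gamma x$ get different colors otherwise.
Recording all bits and colors along orbits maps the darts equivariantly into a fixed compact metrizable zero-dimensional $\Gamma$-space.

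A \emph{limit} of a sequence of finite towers is a weak* cluster point of the images of the uniform measures.
It is $\Gamma$-invariant.
On its support, $\gamma$ fixes a point iff the corresponding color is $0$, and the identities defining a tower hold at all levels eventually present.
So a limit is a tower of measured maps, in which each finite local configuration has its limiting frequency.
Failures of planarity, polyhedrality and freeness are all witnessed by such configurations.

Suppose that at some level, each condition of Lemma \ref{lem:random} with rational parameters eventually holds.
Then any limit satisfies (F) at that level.
It also satisfies (S), and
\begin{equation}\label{eq:large}
\mu(\partial_PB)\ge\delta(\alpha)\quad\text{whenever }\mu(B),\mu(\neg B)>\alpha.
\end{equation}
To see this, approximate the given Borel set by a clopen one, $t$-invariant in the case of (S), and pull that back to the finite towers.
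The quantities involved are continuous under both steps.
For $\kappa$, this is because ignoring clusters of size greater than $m$ makes it local and changes it by at most $1/m$.

\emph{Construction.}
The symmetry group of the hyperbolic tiling by squares, eight at each vertex, is residually finite.
So there are finite maps converging locally to this tiling.
By taking two copies, we may assume each has an even number of vertices.
Fix $k$, use these maps as $\Delta_k$, and choose the pairings $t_k$ by Lemma \ref{lem:random}.
By Lemma \ref{lem:structure}, $\Delta_{k-1}$ is planar and polyhedral in every limit.
In particular, Lemma \ref{lem:random} applies to the finite maps $\Delta_{k-1}$, and we may continue down to $\Delta_0$.

Now choose one tower of each height $k$, so far along its sequence that at every level the first $k$ conditions of Lemma \ref{lem:random} hold, there are at least $k$ vertices, and at most a $1/k$ fraction of the balls of radius $k$ witness a failure of planarity or polyhedrality.
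A limit as $k\to\infty$ is an infinite tower of planar polyhedral maps satisfying (F), (S) and \eqref{eq:large}.

\emph{Small sets in (X).}
Suppose $8\mu(B)<c(\frac18)$.
Let $A_0$ be the set of vertices of faces in $B$, so that $\frac12\mu(B)\le\mu(A_0)\le4\mu(B)$, and let $A:=A_0\cup tA_0$.
Each vertex of $A_0$ is in a cluster of size at least $4$.
Each vertex of $A\setminus A_0$ gives its own edge of $\partial_PB$.
So (S) yields
\[
\tfrac38\mu(A_0)\le\kappa(A)\le\tfrac14\mu(A_0)+\mu(\partial_PB),
\]
whence $\mu(\partial_PB)\ge\mu(B)/16$.
Together with \eqref{eq:large}, this gives (X) with $h=\min(\frac1{16},\delta(\alpha))$, for a fixed rational $\alpha<c(\frac18)/8$.
\end{proof}

From now on, fix $L$ so large that
\begin{equation}\label{eq:L}
\frac{L-1}{3000}-4-\frac{16}h\ge4\Bigl(1+\frac4h\Bigr),
\end{equation}
and fix a tower as in the proposition.
Put $\eta:=1/(4000L)$ and $c_0:=c(\eta)/(4L)$.

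\subsection{Cocycles along the tower}

Let $(\Delta,t)$ be one level of the tower.
A \defn{cocycle} on $\Delta$ is a Borel $\Z/2$-valued function on its connectedness relation with $\psi(x,y)+\psi(y,z)=\psi(x,z)$.
Its \defn{support} is the set of edges on which it equals $1$.
Each face has an even number of edges in the support.
\defn{Flipping} a Borel set $B\subseteq V$ means adding $1_B(x)+1_B(y)$ to $\psi(x,y)$.

\begin{definition}
Let $\|\psi\|$ be the infimum of the measure of the support over all flips of $\psi$.
Let $\|\psi\|_t$ be the infimum over flips of $t$-invariant sets only.
Both are subadditive, and $\|\psi\|\le\|\psi\|_t$.
\end{definition}

An edge $e_i$ of the support is \defn{isolated} if no other edge $e_j$ of its line with $|i-j|\le L$ is in the support.

\begin{lemma}\label{lem:isolated}
If $\|\psi\|_t<c_0$, then after flipping a $t$-invariant set, the support $S$ of $\psi$ and its set $I$ of isolated edges satisfy $\mu(S)\le3000\,\mu(I)$.
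\end{lemma}
\begin{proof}
First arrange that $\mu(S)<c_0$.
We may further assume that $\psi$ is \emph{locally minimal}: flipping one pair $\{v,tv\}$, or two pairs joined by an edge, never removes more edges from $S$ than it adds.
To achieve this, take a finite Borel coloring of these finite sets in which sets of the same color are disjoint and nonadjacent.
Cycle through the colors, performing all improving flips.
Each decreases $\mu(S)$ in proportion to the measure flipped, so by Borel--Cantelli almost every vertex is flipped finitely often.
The limit is locally minimal.
In particular, at most $8$ of the $16$ edges at any pair are in $S$.

Whenever $e_i,e_j\in S$ lie on a line with $0<j-i\le L$, declare both vertices of each pair that the line crosses between them to be \emph{ports}.
The set $\Pi$ of ports is $t$-invariant, and $\mu(\Pi)\le4L\mu(S)<c(\eta)$.
From the definition:
\begin{enumerate}
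\item[(1)] Each edge of $S\setminus I$ has a port as an endpoint.
\item[(2)] If an edge of $S\setminus I$ joins $a$ to a non-port, then the matched edge at $ta$ is in $S$ or joins two ports.
\item[(3)] Each port is on an edge that is in $S$ or joins two ports.
\end{enumerate}
Call a cluster of $\Pi$ \emph{small} if it has at most two vertices, and let $\Lambda$ be the union of the other clusters.
Call a small cluster \emph{marked} if some face at one of its vertices has an edge in $I$.
The marked singletons have measure at most $6\mu(I)$, and the union of all marked clusters has measure at most $12\mu(I)$.
By (1), on the faces at an unmarked small cluster, every edge of $S$ has an endpoint in that cluster.

\emph{Unmarked singletons.}
Let $\{a\}$ be one.
By (3), some edge at $a$ is in $S$.
By parity on the faces at $a$, all eight are.
So no edge at $ta$ is in $S$, and by (2) all eight neighbors of $ta$ are ports.
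Let $W\subseteq\Lambda$ be the set of these vertices $ta$.
No two of them are adjacent, since flipping their two pairs would remove $16$ edges from $S$ and add $14$.
As $\Delta$ is regular, $\mu(W\cup N(W))\ge2\mu(W)$.
Moreover, $W\cup N(W)$ lies in clusters of size at least $9$.

\emph{Unmarked clusters $\{a,b\}$ meeting an edge of $S$.}
An edge $ab$ cannot be the only edge of $S$ on a face.
So we may assume that some edge of $S$ joins $a$ to a non-port.
By polyhedrality, $b$ lies on at most one face at $a$, or on exactly the two faces along an edge $ab$.
Parity on the remaining faces at $a$ shows that all edges from $a$ to non-ports are in $S$.
There are at least seven of these, so at most one edge at $ta$ is in $S$.
By (2), at least six neighbors of $ta$ are ports.
Hence $ta\in\Lambda$.

\emph{Counting.}
Let $m(v)$ be the size of the cluster of $v$, and put $\sigma:=\int_\Lambda(1-2/m)\,d\mu$.
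Then $\sigma\ge\frac13\mu(\Lambda)$ and $\sigma\ge\frac79\cdot2\mu(W)\ge\frac32\mu(W)$.
By (S), $\int_\Pi(1-2/m)\,d\mu\le2\eta\mu(\Pi)$.
The integrand is $-1$ on singletons and $0$ on clusters of size two, so
\[
\sigma\le\mu(W)+6\mu(I)+2\eta\mu(\Pi)\le\tfrac23\sigma+6\mu(I)+2\eta\mu(\Pi).
\]
Thus $\mu(\Lambda)\le54\mu(I)+18\eta\mu(\Pi)$.

Each unmarked small cluster meeting an edge of $S$ contains a vertex of $t\Lambda$, so the union of these clusters has measure at most $2\mu(\Lambda)$.
By (1),
\[
\mu(S)\le\mu(I)+8\bigl(3\mu(\Lambda)+12\mu(I)\bigr)\le1393\,\mu(I)+1728\,\eta L\,\mu(S).
\]
Since $1728\,\eta L<\frac12$, the lemma follows.
\end{proof}

Let $\widetilde E$ be the connectedness relation of $\Delta\cup t$.
Its classes correspond to the components of $\Sigma$, hence to those of $\Delta^t$.
Fix a Borel map $p:F\to V$ choosing a vertex of each face.
Fix a $t$-invariant Borel map $q:V\to F$ choosing a face at $v$ or at $tv$.
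A cocycle $\varphi$ on $\Delta^t$ then gives a cocycle $r\varphi$ on $\Delta$ by
\[
r\varphi(v,w):=\varphi(qv,qw).
\]

\begin{proposition}\label{prop:gap}
If $\|r\varphi\|_t<c_0$, then $\|r\varphi\|_t\le\frac12\|\varphi\|$.
\end{proposition}
\begin{proof}
Let $\psi,S,I$ be obtained from $r\varphi$ by Lemma \ref{lem:isolated}.
The formula defining $\psi$ makes sense on all of $\widetilde E$, and gives $\psi(v,tv)=0$.
The cocycle $\varphi_0(f,g):=\psi(pf,pg)$ on $\Delta^t$ differs from $\varphi$ by a flip.

We measure everything in the units of $\Delta$, which are twice those of $\Delta^t$.
Call a face of $\Delta$ \emph{dirty} if it has an edge in $S$.
It then has at least two, so the dirty faces have measure at most $\mu(S)$.
A $P$-edge in the support of $\varphi_0$ has a dirty endpoint, so these edges have measure at most $4\mu(S)$.
A rung with no dirty endpoint satisfies
\[
\varphi_0(f_i,g_{i+L})=\sum_{i<j<i+L}\psi(e_j).
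\]
Each isolated edge is the only nonzero term of this sum for $L-1$ rungs.
So the rungs in the support of $\varphi_0$ have measure at least $(L-1)\mu(I)-4\mu(S)$.

Now flip any Borel $B\subseteq F$, and let $s$ be the measure of the resulting support.
Replacing $B$ by its complement, assume $\mu(B)\le\mu(\neg B)$.
Looking at $P$-edges and using (X), and then looking at rungs, we get
\[
h\mu(B)\le s+4\mu(S),\qquad s\ge(L-1)\mu(I)-4\mu(S)-4\mu(B).
\]
By Lemma \ref{lem:isolated} and \eqref{eq:L}, these imply $s\ge4\mu(S)$.
Hence $\|\varphi\|=\inf_B s/2\ge2\mu(S)\ge2\|r\varphi\|_t$.
\end{proof}

Composing the maps $r$ takes a cocycle $\varphi$ on $\Delta_0$ to a cocycle $r^j\varphi$ on $\Delta_j$.

\begin{lemma}\label{lem:big}
For every $j\ge1$, some cocycle $\varphi$ on $\Delta_0$ has $\|r^j\varphi\|_{t_j}\ge h/2$.
\end{lemma}
\begin{proof}
By (F), any cocycle $\psi$ on $\Delta$ extends to $\widetilde E$ with $\psi(v,tv)=0$.
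Put $\varphi(f,g):=\psi(pf,pg)$.
Then $r\varphi$ differs from $\psi$ by flipping the $t$-invariant set $\{v\mid\psi(v,pqv)=1\}$.
Also, $r$ takes flips to flips of $t$-invariant sets.
So, up to flipping a $t_j$-invariant set, every cocycle on $\Delta_j$ has the form $r^j\varphi$.

Let $A$ be a Borel set containing one vertex of each $t_j$-pair, and let $\psi(x,y):=1_A(x)+1_A(y)$.
For $t_j$-invariant $B$, the set $A\mathbin\triangle B$ has measure $\frac12$.
By (X) at level $j+1$, its edge boundary in $\Delta_j$ has measure at least $h/2$.
Thus $\|\psi\|_{t_j}\ge h/2$.
\end{proof}

\subsection{The obstruction to a treeing}

Proposition \ref{prop:gap} forbids an interval of values, and a treeing supplies continuous paths of cocycles, which cannot jump over it.
This is the same principle as in overlap gap arguments \cite{Gam}.

\begin{theorem}\label{thm:planar}
The graph of $\Delta_0$ is $8$-regular with planar components.
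Its connectedness relation preserves $\mu$, is ergodic, and is not $\mu$-treeable.
\end{theorem}
\begin{proof}
Ergodicity follows from (X) at level $1$, so only the last claim needs proof.
The components are infinite, since the lines are, so every countable set is null.

Suppose $T$ is a treeing on an invariant conull set.
Label the edges of $T$ by a Borel injection into $(0,1]$.
Each edge of $\Delta_0$ \emph{uses} the finitely many labels on the $T$-path between its endpoints.
For each $s\in[0,1]$, the measure of the edges using a label within $\varepsilon$ of $s$ tends to $0$ with $\varepsilon$.
By compactness, there are $0=s_0<\dots<s_m=1$ such that for each $i$, the edges using a label in $(s_{i-1},s_i]$ have measure less than $c_0$.

Let $\varphi$ be any cocycle on $\Delta_0$.
Cocycles may be prescribed freely on the edges of $T$.
For $s\in[s_{i-1},s_i]$, let $\varphi_{i,s}$ agree with $\varphi$ on the edges of $T$ with labels in $(s_{i-1},s]$ and vanish on the others.
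Then $\|\varphi_{i,s}\|\le c_0$ and $\varphi=\sum_i\varphi_{i,s_i}$.
As $s'\to s$, we have $\varphi_{i,s'}\to\varphi_{i,s}$ pointwise outside at most one component.
By dominated convergence and subadditivity, each function
\[
u_j(s):=\|r^j\varphi_{i,s}\|_{t_j}\qquad(j\ge1)
\]
is continuous.
It vanishes at $s_{i-1}$.

Suppose that $\|r^{j-1}\varphi_{i,s}\|\le2^{1-j}c_0$ for all $s$, as is the case for $j=1$.
By Proposition \ref{prop:gap}, $u_j$ takes no value in $(2^{-j}c_0,c_0)$.
By continuity, $\|r^j\varphi_{i,s}\|\le u_j(s)\le2^{-j}c_0$ for all $s$.
By induction this holds for every $j$.
Summing over $i$ gives
\[
\|r^j\varphi\|_{t_j}\le m\,2^{-j}c_0\qquad\text{for all $\varphi$ and all $j\ge1$.}
\]
Since $m$ depends only on $T$, this contradicts Lemma \ref{lem:big} for large $j$.
\end{proof}

\end{document}
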